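\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathsf A}
\newcommand{\Can}{\mathfrak C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\ii}{\mathrm i}
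\newcommand{\eps}{\varepsilon}

\title[Isomorphic factors from R\"over--Nekrashevych groups]{Isomorphic von Neumann algebras arising from R\"over--Nekrashevych Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that R\"over's simple group, which contains the Grigorchuk group, has the same group von Neumann algebra as Thompson's group $V$. More generally, let $G$ be a finitely generated self-similar group of bounded automata on $d$ letters. Then the R\"over--Nekrashevych group $V_{d^n}(G)$ and the Higman--Thompson group $V_{d^n}$ have isomorphic II$_1$ factors for every sufficiently divisible $n$, and for spinal groups one may take $n=1$. We also show that $L(V)$ is the factor of infinitely many simple groups of type $\mathrm F_\infty$ and of continuum many finitely generated simple groups.
\end{abstract}

\maketitle
\tableofcontents

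\section{Introduction}

A countable ICC group $\Gamma$ gives rise to a II$_1$ factor $L(\Gamma)$, and a basic problem is to decide which groups give the same factor. All amenable ICC groups do, by Connes' theorem \cite{Co}, and it was recently shown that all non-abelian free groups do \cite{OAI}. At the other extreme are the W$^*$-superrigid groups, first found by Ioana, Popa and Vaes \cite{IPV}, which are determined by their factors.

This paper addresses the problem for relatives of Thompson's group $V$. Many of these groups are simple, and by Rubin's theorem \cite{Ru} each remembers its action on the Cantor set, so they are easy to tell apart as groups. We show that a large family of them cannot be told apart by their von Neumann algebras.

\subsection{Statement of the results}

A self-similar group $G$ of automorphisms of the rooted $d$-ary tree combines with the Higman--Thompson group $V_d$ to form the \emph{R\"over--Nekrashevych group} $V_d(G)$ \cite{Ro,Ne04}. Skipper and Zaremsky showed that these groups arise from cloning systems \cite{SZ}. The first example was R\"over's group, where $G$ is the Grigorchuk group. It is finitely presented and simple, and it is not isomorphic to $V$, since every torsion subgroup of $V$ is locally finite \cite{Ro}.

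Bashwinger and Zaremsky began the study of the factors of cloning system groups \cite{BZ}. DeBonis, de Santiago and Khan proved that $L(V_d)$ is prime, and asked whether the other ``$V$-like'' groups follow the same pattern \cite{DdSK}. Bashwinger and DeBonis then proved that every countable R\"over--Nekrashevych group is non-inner amenable and has a prime factor \cite{BD}. These results leave open whether the factors in question differ from $L(V_d)$. For the most studied self-similar groups, they do not.

\begin{introthm}[Corollaries \ref{cor:spinal} and \ref{cor:bounded}]\label{A}
The von Neumann algebra of R\"over's group is isomorphic to $L(V)$. More generally:
\begin{enumerate}
\item $L(V_d(G))\cong L(V_d)$ for every countable self-similar spinal group $G$ on $d$ letters.
\item For every finitely generated self-similar group $G$ of bounded automata on $d$ letters there is $n_0$ such that $L(V_{d^n}(G))\cong L(V_{d^n})$ whenever $n_0$ divides $n$.
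\end{enumerate}
\end{introthm}

In (2), $G$ acts on the alphabet of words of length $n$. Part (1) covers the Grigorchuk, Gupta--Sidki and \v Suni\'c groups. Part (2) covers the Basilica group and, more generally, the iterated monodromy groups of all post-critically finite polynomials \cite{Ne05}.

Every von Neumann algebraic property of $V_d$ passes to these groups. For instance, they have the Haagerup property, by \cite{Fa,Hu,Ch}, and their factors are Connes embeddable, by \cite{CJM}. Theorem \ref{A} also shows that $V$ is not W$^*$-superrigid, even among simple groups. In fact the failure is as large as possible.

\begin{introthm}[Corollaries \ref{cor:fp} and \ref{cor:continuum}]\label{B}
There are infinitely many pairwise non-isomorphic simple groups of type $\mathrm F_\infty$, and continuum many pairwise non-isomorphic finitely generated simple groups, whose von Neumann algebras are isomorphic to $L(V)$.
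\end{introthm}

Both results come from a theorem about \emph{bounded extensions} of $V_d$ (Definition \ref{def:ext}). These are finite germ extensions, in the sense of Belk, Hyde and Matucci \cite{BHM}, obtained by adjoining homeomorphisms of bounded complexity that are singular only at a constant sequence.

\begin{introthm}[Theorem \ref{thm:main}]\label{C}
If $\Gamma$ is a bounded extension of $V_d$, then $L(\Gamma)\cong L(V_d)$. Moreover, the inclusion $L(V_d)\subseteq L(\Gamma)$ is a pointwise $\|\cdot\|_2$-limit of $*$-isomorphisms from $L(V_d)$ onto $L(\Gamma)$.
\end{introthm}

In particular, the inclusion extends to an isomorphism of tracial ultrapowers.

\subsection{Comments on the Proofs}

The groupoid of tree pair diagrams is freely generated by its carets. Replacing the carets by arbitrary unitaries therefore gives a representation of $V_d$, and it turns out to be trace preserving automatically (Proposition \ref{prop:free}). Freeness is well known, see \cite{Br}, and Jones used it to construct representations \cite{Jo}. The statement about the trace is a simple case of the character rigidity of Dudko and Medynets \cite{DM}. What remains is to find unitaries that generate $L(\Gamma)$.

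In Section \ref{sec:pert} we obtain them by three small perturbations of the carets along the singular rays. The first makes the action of the new germs beside each ray expressible through carets that are never perturbed. The required change is large, but we spread it over $N$ levels of the tree. Errors on different levels are orthogonal, so the change becomes a contraction with constant $O(N^{-1/2})$ and can be undone. The second perturbation handles germs that carry one ray to another. It turns their recursion into a critical branching process, which dies out. The third handles germs that fix a ray, by a Baire category argument.

Spreading a unitary over many steps is the idea of Berg's technique \cite{Be}, and finding generators by Baire category is standard in ergodic theory \cite{BKS}. The plan of perturbing free generators until they capture an additional element is also that of the proof that $L(\mathbb F_2)\cong L(\mathbb F_3)$ in \cite{OAI}. The perturbations there are polynomial flows controlled by free probability, and we use no result of that paper.

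\section{Preliminaries}

\subsection{von Neumann Algebras}

We write $\tau$ for the trace and $\|y\|_2=\tau(y^*y)^{1/2}$. Two standard facts will be used. First, a unital finite-dimensional $*$-subalgebra of a II$_1$ factor can be unitarily conjugated into any given II$_1$ subfactor. Second, self-adjoint elements $h,h'$ of the $L^2$-space of a tracial von Neumann algebra are affiliated operators, and $\|e^{\ii h}-e^{\ii h'}\|_2\le\|h-h'\|_2$.

\subsection{Bounded Extensions of $V_d$}

Let $\A$ be an alphabet of $d\ge2$ letters and let $\Can=\A^{\mathbb N}$. A finite word $\mu$ defines a cylinder $[\mu]=\mu\Can$. A map of the form $\mu\eta\mapsto\nu\eta$ is called \emph{canonical}. The Higman--Thompson group $V_{d,r}$ consists of the locally canonical homeomorphisms of a disjoint union of $r$ copies of $\Can$. We write $V_d=V_{d,1}$ and $V=V_2$. The following facts are standard \cite{Hi}.
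\begin{enumerate}
\item[(V1)] $V_{d,r}$ is generated by elements of finite order, and $V$ is simple.
\item[(V2)] Given two $n$-tuples of disjoint cylinders, each with non-empty complement, some element of $V_{d,r}$ maps the first canonically onto the second.
\item[(V3)] A finite subgroup of $V_{d,r}$ canonically permutes the members of some partition into cylinders.
\end{enumerate}

For a homeomorphism $g$ of $\Can$, let $g^\mu$ act on $[\mu]$ by $\mu\eta\mapsto\mu g(\eta)$ and trivially elsewhere. For $i\in\A$ put $S_i=\Can\setminus[i]$.

\begin{definition}
Let $i,j\in\A$. A sequence $(g_t)_{t\ge1}$ of locally canonical homeomorphisms $S_i\to S_j$ defines a homeomorphism $g$ of $\Can$ by
\[
g(i^\infty)=j^\infty,\qquad g(i^{t-1}\eta)=j^{t-1}g_t(\eta)\quad(\eta\in S_i).
\]
We say that $g$ is \emph{directed from $i$ to $j$}, with \emph{sides} $g_t$. Its \emph{shift} $\sigma g$ has sides $(g_2,g_3,\dots)$.
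\end{definition}

\begin{definition}\label{def:ext}
Let $\cF$ be a finite groupoid of locally canonical homeomorphisms with objects $S_i$, $i\in\A$, and assume that $\cF$ is not connected. Let $\cK$ be a countable set of directed homeomorphisms whose sides all lie in $\cF$. We call $\Gamma=\langle V_d,\cK\rangle$ a \emph{bounded extension} of $V_d$.
\end{definition}

\begin{lemma}\label{lem:copies}
If $g$ is directed, then $\langle V_d,g\rangle=\langle V_d,g^\mu\rangle=\langle V_d,\sigma g\rangle$ for every word $\mu$.
\end{lemma}

\begin{proof}
Let $g$ be directed from $i$ to $j$. Let $v\in V_d$ agree with $g_1$ on $S_i$ and map $[i]$ canonically onto $[j]$. Then
\begin{equation}\label{eq:copies}
g^\mu=v^\mu(\sigma g)^{\mu i}.
\end{equation}
By (V2), $(\sigma g)^{\mu i}$ is conjugate to $(\sigma g)^i$ under $V_d$. Hence $\langle V_d,g^\mu\rangle=\langle V_d,(\sigma g)^i\rangle$ for every $\mu$, including the empty word. This gives the first equality. Applying the first equality to $\sigma g$ gives the second.
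\end{proof}

An automorphism $g$ of the tree $\A^*$ has \emph{sections} $g|_\mu$, defined by $g(\mu\eta)=g(\mu)g|_\mu(\eta)$. It is \emph{finitary} if all its sections on some level are trivial, and then it lies in $V_d$. It is a \emph{bounded automaton} if it has finitely many distinct sections and the number of vertices on level $n$ with non-trivial section is bounded in $n$. A group $G$ of automorphisms is \emph{self-similar} if it is closed under sections. In that case $V_d(G)$ is the group generated by $V_d$ and all $g^\mu$ with $g\in G$.

\begin{example}\label{ex:spinal}
A \emph{spinal group} is generated by permutations of the first letter together with automorphisms directed from one fixed letter to itself, whose sides change only the first two letters. Here $\cF$ is a finite group at one object and is trivial at the others. The Grigorchuk group is the case where $d=2$, the fixed letter is $1$, and the sequences of sides are the three shifts of $(a,a,1,a,a,1,\dots)$, with $a$ exchanging $[00]$ and $[01]$.
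\end{example}

\begin{example}\label{ex:odometer}
The adding machine in base $d$ is directed from $d-1$ to $0$. It generates a bounded extension of $V_d$ when $d\ge3$.
\end{example}

\section{Generators for $L(V_d)$}

Fix a bounded extension $\Gamma=\langle V_d,\cK\rangle$. By Lemma \ref{lem:copies}, we may enlarge $\cK$ without changing $\Gamma$ so that the following hold: $\cK$ is a countable groupoid with object set $\A$, and a directed homeomorphism with sides in $\cF$ belongs to $\cK$ if and only if its shift does. The connected components of $\cK$ partition $\A$ into at least two sets, which we call \emph{parts}.

\subsection{Tree Diagrams with Types}

A \emph{type} is a pair $(I,l)$, where $I$ is a part and $l\in\{1,2,3\}$. Letters act on types by
\[
(I,l)\cdot a=\begin{cases}(I,\min(l+1,3))&\text{if }a\in I,\\ (I',1)&\text{if }a\in I'\ne I.\end{cases}
\]
If a word $\mu$ has length at least three, then $T\cdot\mu$ does not depend on the type $T$.

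A \emph{list} is a non-empty finite sequence of types, whose entries we call \emph{cells}. It stands for a disjoint union of copies of $\Can$, one for each cell. Concatenation of lists is written as juxtaposition, and disjoint union of maps is written $\otimes$. Let $\cV$ be the groupoid whose objects are the lists and whose arrows are all locally canonical homeomorphisms, regardless of types. It contains the \emph{permutations}, which reorder cells together with their types, and the \emph{carets}
\[
\kappa_T\colon T\longrightarrow (T\cdot a)_{a\in\A},
\]
which send $a\eta$ to the point $\eta$ of the cell indexed by $a$. A \emph{forest} is a composite of arrows $1\otimes\kappa_T\otimes1$.

Let $\cG$ be the groupoid generated, under composition and $\otimes$, by $\cV$ and the elements of $\cK$, viewed as arrows between lists of length one. The automorphism group of a type $T$ is $V_d$ in $\cV$. In $\cG$ it is generated by $V_d$ and the elements $g^\mu$ with $g\in\cK$, so it is $\Gamma$ by Lemma \ref{lem:copies}.

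Let $\cM$ be the von Neumann algebra generated by the left regular representation of $\cG$, and put $\cM(X,Y)=1_Y\cM1_X$. Thus $\cM(T,T)=L(\Gamma)$. The canonical semifinite trace $\tau$ has $\tau(1_X)=1$, and the arrows are orthonormal. The product $\otimes$ extends bilinearly and separately normally to these corners, with $\|y\otimes y'\|_2=\|y\|_2\|y'\|_2$.

A \emph{tensor subalgebra} is a von Neumann subalgebra of $\cM$ that contains all permutations, including the identities $1_X$, and is closed under $\otimes$. We write $W^*(\cdots)$ for the tensor subalgebra generated by a family of elements.

\begin{proposition}\label{prop:free}
For each type $T$ let $u_T$ be a unitary in $\cM$ with the same source and target as $\kappa_T$. There is a unique functor $\Phi$ from $\cV$ to unitaries in $\cM$ that respects $\otimes$, fixes lists and permutations, and sends $\kappa_T$ to $u_T$. If the $u_T$ generate $\cM$ as a tensor subalgebra, then $\Phi$ extends to a trace preserving isomorphism $L(V_d)\to L(\Gamma)$.
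\end{proposition}

\begin{proof}
Every arrow of $\cV$ has the form $f'^{-1}pf$, with $f,f'$ forests and $p$ a permutation. Indeed, take any tree pair diagram and expand all leaves by three more levels, so that matched leaves have equal types. Send this arrow to $\Phi(f')^*p\,\Phi(f)$, where $\Phi(f)$ is obtained by substituting $u_T$ for $\kappa_T$. Expanding a matched pair of leaves does not change the value, because $u_T$ is unitary. Any two diagrams for one arrow have a common expansion, so $\Phi$ is well defined. Passing to common expansions also shows that it is multiplicative.

Let $g\ne1$ be an automorphism of $T$ in $\cV$. We claim that $\tau(\Phi(g))=0$. Choose disjoint cylinders $[\mu],[\nu]$ such that $g$ maps the first canonically onto the second and $T\cdot\mu=T\cdot\nu=:T'$. For $y\in\cM(T',T')$ put
\[
y_\mu=\Phi(f)^*(1\otimes y\otimes1)\Phi(f),
\]
where $f$ is a forest with $\mu$ as a leaf and $y$ is placed at that leaf. This does not depend on $f$. Define $y_\nu$ likewise. Then $\Phi(g)y_\mu=y_\nu\Phi(g)$, so for unitary $y$,
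\[
\tau(\Phi(g))=\tau(y_\mu^*\Phi(g)y_\mu)=\tau(y_\mu^*y_\nu\Phi(g)).
\]
As $y$ runs over the infinitely many automorphisms of $T'$ in $\cV$, the elements $y_\mu^*y_\nu$ are orthonormal. The claim follows from Bessel's inequality.

Hence $\Phi$ extends to a trace preserving embedding of $L(V_d)$ into $\cM(T,T)$. The weakly closed span of $\Phi(\cV)$ is the tensor subalgebra generated by the $u_T$, and its corner at $T$ is the image of this embedding.
\end{proof}

\subsection{Distance to a Tensor Subalgebra}

Let $\cN$ be a tensor subalgebra and let $E$ be the trace preserving conditional expectation onto it. For $y$ in a corner $\cM(X,Y)$, or in its $L^2$-completion, put $\delta(y)=\|y-E(y)\|_2$. This is the distance from $y$ to $\cN$. It is unchanged when $y$ is multiplied by a unitary of $\cN$.

\begin{lemma}\label{lem:delta}
The following hold.
\begin{enumerate}
\item $\delta(yy')\le\|y\|\delta(y')+\delta(y)\|y'\|$ and $\delta(1\otimes y\otimes1)\le\delta(y)$.
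\item $\delta(e^{\ii h})\le\delta(h)$ for self-adjoint $h$.
\item If $y=\sum_t1\otimes y_t\otimes1$, where the $y_t$ act on disjoint sets of cells, then $\delta(y)^2\le\sum_t\delta(y_t)^2$.
\item $\delta(y\otimes y')^2\le1-(1-\delta(y)^2)(1-\delta(y')^2)$ for unitaries $y,y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case replace every element by its image under $E$, which yields an element of $\cN$ or of $L^2(\cN)$. In (3) the errors $y_t-E(y_t)$ have trace zero, so they contribute orthogonal vectors. In (4) the squared error is $1-\|E(y)\|_2^2\|E(y')\|_2^2$.
\end{proof}

We need one more piece of notation. Let $x$ be a type, $\beta$ a list and $u\in\cM(x,x\beta)$ a unitary. Define $u^{(t)}\in\cM(x,x\beta^t)$ by $u^{(1)}=u$ and $u^{(t)}=(u\otimes1_{\beta^{t-1}})u^{(t-1)}$. For $y$ in $\cM(\beta,\beta)$ or its $L^2$-completion, put
\[
[y]^u_t=u^{(t)*}(1_x\otimes y\otimes1_{\beta^{t-1}})u^{(t)}.
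\]
This is $y$ acting on the $t$-th copy of $\beta$ split off by $u$. Elements with different $t$ lie in different tensor factors, and
\begin{equation}\label{eq:shift}
u[y]^u_1u^*=1\otimes y,\qquad u[y]^u_{t+1}u^*=[y]^u_t\otimes1.
\end{equation}

\section{Perturbations Along Singular Rays}\label{sec:pert}

Let $\cD$ be the tensor subalgebra generated by the carets of all types $(I,1)$ and $(I,2)$. These carets will never be perturbed. The constructions below are carried out for each part $I$, which we omit from the notation.

Rename the letters of $I$ as $1,\dots,r$, and put $x=(I,3)$. Let $s\colon x\to x^r\alpha$ be the caret $\kappa_x$ followed by a permutation that lists the children $1,\dots,r$ first. The list $\alpha$ is non-empty, and its cells have types $(I',1)$. Put $\beta=x^{r-1}\alpha$, so that $x^r\alpha=x\beta$. We regard $\cM(\alpha,\alpha)$ as a subalgebra of $\cM(\beta,\beta)$.

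Let $p_j$ exchange the first and $j$-th cells of $x^r\alpha$, with $p_1=1$, and put $s_j=p_js$. Then $s_j$ identifies $S_j$ with $\beta$. If $g\in\cK$ is directed from $i$ to $j$, where $i,j\in I$, then as arrows
\begin{equation}\label{eq:rec}
s_j\,g\,s_i^*=\sigma g\otimes g_1.
\end{equation}

Let $F$ be the finite group $\cF(S_1,S_1)$ and let $K\le F^{\mathbb N}$ be the group of elements of $\cK$ directed from $1$ to $1$. Note that $\sigma K=K$. For $2\le j\le r$ choose $\lambda_j\in\cK$ directed from $1$ to $j$. Let $\psi_j$ be its first side, and put $k_{(j)}=\lambda_j^{-1}\,\sigma\lambda_j\in K$. The component of $\cK$ over $I$ is generated by $K$ and the $\lambda_j$.

\subsection{Conjugating the Sides}

Call an element of $\cM$ \emph{polynomial} if it is a finite sum of products of elements of $\cD$ and arrows of $\cV$.

\begin{lemma}\label{lem:sides}
There are commuting hyperfinite II$_1$ factors $B,Q_2,\dots,Q_r\subseteq\cD(\alpha,\alpha)$ and unitaries $w_1,\dots,w_r\in\cM(\beta,\beta)$ with the following properties.
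\begin{enumerate}
\item For $f\in F$, the unitary $\pi(f):=w_1fw_1^*$ lies in a fixed unital matrix subalgebra of $B$. It has trace zero if $f\ne1$.
\item For $j\ge2$, the unitary $Z_j:=w_j\psi_jw_1^*$ lies in $Q_j$ and is a scalar multiple of a self-adjoint unitary of trace zero.
\item $w_j=e^{\ii h_{j,1}}\cdots e^{\ii h_{j,m}}$, where each $h_{j,l}$ is self-adjoint, polynomial and of trace zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose letters $a,b$ in different parts, and let $z=(I_a,1)$, where $I_a$ is the part containing $a$. Expanding $z$ along the words $ba$ and $aba$ uses only carets in $\cD$ and produces two cells of type $z$. Each cell of $\alpha$ either has type $z$ or has a child of type $z$. So for every $n$ there is a forest $\alpha\to z^n\alpha'$ in $\cD$, up to a permutation, with $\alpha'$ non-empty. For the same reason, $\cD(z,z)$ contains the group $S_\infty$ of finitary permutations of an infinite family of disjoint cylinders of type $z$.

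By (V3), after shrinking the cylinders, $F$ permutes canonically and faithfully some $n$ disjoint cylinders of $\beta$ with non-empty complement. By (V2), an automorphism $\gamma$ of $\beta$ in $\cV$ maps them canonically onto the $n$ cells $z$ found above. After expanding $\alpha$ and reordering the cells, we have
\[
\gamma f\gamma^{-1}=\pi(f)\otimes\chi(f)\qquad(f\in F).
\]
Here $\pi$ is a faithful action by permutations of $z^n$, and $\chi$ is an action by arrows of $\cV$ on the remaining cells.

The ICC locally finite group $S_\infty\wr\mathrm{Sym}(n)$ generates a hyperfinite II$_1$ factor $\tilde B\subseteq\cD(z^n,z^n)$, which contains $\pi(F)$. Since $\tau(\pi(f))=0$ for $f\ne1$, there is a projection $e\in\tilde B$ whose conjugates $e_f=\pi(f)e\pi(f)^*$ form a partition of unity. The $e_f$ and $\pi(f)$ generate a matrix algebra. We can therefore write $\tilde B=B\,\bar\otimes\, Q_2\,\bar\otimes\cdots\bar\otimes\, Q_r$ with this matrix algebra inside $B$.

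The unitary $w=\sum_fe_f\otimes\chi(f)^{-1}$ satisfies $w(\pi(f)\otimes\chi(f))=(\pi(f)\otimes1)w$. Put $w_1=w\gamma$. For $j\ge2$ put $w_j=Z_jw_1\psi_j^{-1}$, where $Z_j\in Q_j$ is a self-adjoint unitary of trace zero. Then (1) and (2) hold.

A unitary of finite order has the form $e^{\ii h}$, with $h$ a self-adjoint linear combination of its powers. Applying this to each $\chi(f)^{-1}$ shows that $w=e^{\ii h}$ with $h$ polynomial. The same remark applies to $Z_j$, and by (V1) the arrows $\gamma$ and $\psi_j^{-1}$ are products of such exponentials. Subtracting the traces of the exponents only multiplies each $w_j$ by a scalar, and gives (3).
\end{proof}

\subsection{Spreading the Conjugation}

\begin{proposition}\label{prop:spread}
Let $\eps>0$. For each part there are a unitary $u\in\cM(x,x\beta)$ with $\|u-s\|_2<\eps$ and unitaries $v_1,\dots,v_r\in W^*(\cV)$ on $x$ such that:
\begin{enumerate}
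\item $p_ju\,v_j=(v_j\otimes w_j)s_j$ for $1\le j\le r$;
\item the tensor subalgebra generated by $\cD$ and the unitaries $u$ of all the parts contains $\cV$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a large integer $N$ and put $L=(m+1)N$. Consider tuples $(H_1,\dots,H_r)$ of self-adjoint elements of trace zero in the $L^2$-space of the corner of $W^*(\cV)$ at $x$. Place $H_j$ on the $j$-th cell of $x^r\alpha$, and define $\bar H_j$ on $\beta$ by
\[
p_j\Big(\sum_{j'}H_{j'}\Big)p_j=H_j\otimes1+1\otimes\bar H_j.
\]
Thus $\bar H_j$ is the sum of the other $H_{j'}$, acting on distinct cells of $\beta$. Set
\[
y_{j,t}=\begin{cases}-\bar H_j/N&\text{if }1\le t\le N,\\ h_{j,l}/N&\text{if }lN<t\le(l+1)N,\ 1\le l\le m.\end{cases}
\]
We solve the equations
\begin{equation}\label{eq:H}
H_j=\sum_{t=1}^L[y_{j,t}]^{s_j}_t\qquad(1\le j\le r).
\end{equation}
The summands are orthogonal. The right-hand side is therefore an affine map of the tuple with Lipschitz constant at most $(r/N)^{1/2}$ for the norm $\max_j\|H_j\|_2$. For large $N$ there is a unique solution, and $\|H_j\|_2=O(N^{-1/2})$. Define
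\[
u=(e^{\ii H_1}\otimes\dots\otimes e^{\ii H_r}\otimes1_\alpha)s,\qquad u_j=p_ju=(e^{\ii H_j}\otimes e^{\ii\bar H_j})s_j.
\]
Then $\|u-s\|_2=O(N^{-1/2})$.

\emph{Proof of (1).} Put $b_{j,t}=e^{\ii y_{j,t}}e^{\ii y_{j,t+1}}\cdots e^{\ii y_{j,L}}$ and $b_{j,L+1}=1$. Note that $b_{j,1}=e^{-\ii\bar H_j}w_j$. Let $v_j=\prod_{t\le L}[b_{j,t}]^{s_j}_t$. The summands of \eqref{eq:H} lie in different tensor factors, so $e^{\ii H_j}=\prod_t[e^{\ii y_{j,t}}]^{s_j}_t$. By \eqref{eq:shift},
\[
u_jv_j=\Big(\prod_{t\le L}[e^{\ii y_{j,t}}b_{j,t+1}]^{s_j}_t\otimes e^{\ii\bar H_j}b_{j,1}\Big)s_j=(v_j\otimes w_j)s_j.
\]

\emph{Proof of (2).} We first rewrite \eqref{eq:H} in terms of $u_j$. Iterating (1) gives $u_j^{(t)}v_j=(v_j\otimes w_j^{\otimes t})s_j^{(t)}$. Hence $[y]^{u_j}_t=v_j[w_j^*yw_j]^{s_j}_tv_j^*$, or equivalently
\[
[y]^{s_j}_t=[w_jb_{j,t}^*\,y\,b_{j,t}w_j^*]^{u_j}_t\qquad(t\le L).
\]
For $t\le N$, the unitary $w_jb_{j,t}^*$ is an exponential of $\bar H_j$ and commutes with $y_{j,t}$. For $lN<t\le(l+1)N$, it is $e^{\ii h_{j,1}}\cdots e^{\ii h_{j,l-1}}$ times an exponential of $h_{j,l}$. Let $h'_{j,l}$ be the conjugate of $h_{j,l}$ by $e^{\ii h_{j,1}}\cdots e^{\ii h_{j,l-1}}$, which does not depend on $N$. We obtain
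\begin{equation}\label{eq:Hu}
H_j=-\frac1N\sum_{t=1}^N[\bar H_j]^{u_j}_t+\frac1N\sum_{l=1}^m\ \sum_{t=lN+1}^{(l+1)N}[h'_{j,l}]^{u_j}_t.
\end{equation}

Let $\delta$ be the distance to the tensor subalgebra in (2). Let $\Delta$ be the maximum of $\delta(H_j)$ over all parts and all $j$. By Lemma \ref{lem:delta}, $\delta(s)\le d\Delta$ for every part, and $\delta(\bar H_j)^2\le d\Delta^2$. Every arrow of $\cV$ is a product of arrows in $\cD$ and arrows $1\otimes s^{\pm1}\otimes1$. So Lemma \ref{lem:delta}(1) and (2) give $\delta(h'_{j,l})\le C\Delta$, with $C$ independent of $N$. Since $u_j$ belongs to the subalgebra, \eqref{eq:Hu} and Lemma \ref{lem:delta}(3) give
\[
\delta(H_j)^2\le\frac1N\Big(\delta(\bar H_j)^2+\sum_l\delta(h'_{j,l})^2\Big)\le\frac{d+mC^2}{N}\,\Delta^2.
\]
For large $N$ this forces $\Delta=0$. The subalgebra then contains every $s$, and hence $\cV$.
\end{proof}

\subsection{Absorbing the Germs that Fix a Ray}

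\begin{proposition}\label{prop:baire}
Let $u\in\cM(x,x\beta)$ be a unitary and let $k\mapsto\hat k$ be a unitary representation of $K$ in $\cM(x,x)$ such that
\begin{equation}\label{eq:khat}
u\hat ku^*=\widehat{\sigma k}\otimes\pi(k_1)\qquad(k\in K).
\end{equation}
Let $R$ be the von Neumann algebra generated by the $\hat k$ and the $[b]^u_t$, for $b\in B$ and $t\ge1$. For $\rho\in\mathcal U(R)$, let $R_\rho$ be generated by the $[b]^{u\rho}_t$ alone. Then $R_\rho=R$ for a $\|\cdot\|_2$-dense set of $\rho\in\mathcal U(R)$.
\end{proposition}

\begin{proof}
By \eqref{eq:shift}, \eqref{eq:khat} and $\sigma K=K$, we have $uRu^*=R\,\bar\otimes\,B$. The same holds for $u\rho$, so $R_\rho\subseteq R$.

Choose increasing finite-dimensional $*$-subalgebras $B_n\subseteq B$ that contain $\pi(F)$ and have dense union. Let $A_n$ be the linear span of the finite products $\hat k\prod_t[b_t]^u_t$ with $b_t\in B_n$. Iterating \eqref{eq:khat} gives $\hat k[b]^u_t\hat k^*=[\pi(k_t)b\pi(k_t)^*]^u_t$, so $A_n$ is a $*$-algebra. The group $F^{\mathbb N}$ is locally finite, so $A_n$ is a directed union of finite-dimensional $*$-algebras. Moreover $uA_nu^*\subseteq A_n\otimes B_n$, and $\bigcup_nA_n$ is dense in $R$.

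\textbf{Step 1: $R$ is a factor.} Let $E_t(y)\in R$ be obtained from $u^{(t)}yu^{(t)*}$ by applying the trace to $B^{\otimes t}$. Let $y=\hat k\prod_l[b_l]^u_l$, with $b_l=1$ for almost all $l$. For large $t$,
\[
E_t(y)=\prod_{l\le t}\tau(\pi(k_l)b_l)\cdot\widehat{\sigma^tk}.
\]
This vanishes for large $t$ if infinitely many $k_l$ are non-trivial, and otherwise $\sigma^tk=1$ for large $t$. In both cases $E_t(y)$ is eventually a scalar, necessarily $\tau(y)$. By density, $\|E_t(y)-\tau(y)\|_2\to0$ for all $y\in R$. If $y$ is central, then $u^{(t)}yu^{(t)*}\in R\otimes1$, so $\|E_t(y)-\tau(y)\|_2=\|y-\tau(y)\|_2$. Thus $y$ is a scalar.

\textbf{Step 2: category.} For $y\in\bigcup_nA_n$ and $\eps>0$, let $O(y,\eps)$ be the set of $\rho$ with $\operatorname{dist}_2(y,R_\rho)<\eps$. It is open, since $\rho\mapsto(u\rho)^{(t)}$ is continuous for each $t$. The space $\mathcal U(R)$ is complete and $R$ is separable. By Baire's theorem it suffices to show that each $O(y,\eps)$ is dense.

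The unitaries of $\bigcup_nA_n$ are dense in $\mathcal U(R)$. So fix $n$ with $y\in A_n$ and a unitary $\rho_0\in A_n$, and put $u_0=u\rho_0$. Choose a projection $q\in B_n'\cap B$ of small positive trace. Then choose $t_0$ with $\|y\|(1-\tau(q))^{t_0/2}<\eps$. There is a finite-dimensional unital $*$-subalgebra $A\subseteq A_n$ such that
\[
y_t:=u_0^{(t)}yu_0^{(t)*}\in A\otimes B_n^{\otimes t}\qquad(1\le t\le t_0).
\]
By Step 1, $R\,\bar\otimes\,qBq$ is a II$_1$ factor. It therefore contains a unitary $a$ that conjugates the finite-dimensional algebra $A\otimes B_nq$ into $1\otimes qBq$. Put
\[
U=\big(a+1\otimes(1-q)\big)u_0.
\]
Then $U=u\rho$ for some $\rho\in\mathcal U(R)$, and $\|\rho-\rho_0\|_2\le2\tau(q)^{1/2}$.

Let $q_t=1_x\otimes q\otimes(1-q)^{\otimes(t-1)}$. By induction on $t$, the unitaries $U^{(t)}$ and $u_0^{(t)}$ agree after multiplication on the left by $1_x\otimes(1-q)^{\otimes t}$. Consequently
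\[
q_tU^{(t)}=(a\otimes1)q_tu_0^{(t)}.
\]
The projections
\[
e_t=U^{(t)*}q_tU^{(t)}=u_0^{(t)*}q_tu_0^{(t)}=[q]^U_t\prod_{l<t}[1-q]^U_l
\]
are orthogonal and lie in $R_\rho$. For $t\le t_0$, $e_t$ commutes with $y$, because $q_t$ commutes with $y_t$. Hence
\[
U^{(t)}(e_ty)U^{(t)*}=(a\otimes1)\,q_ty_t\,(a^*\otimes1)\in1_x\otimes B^{\bar\otimes t},
\]
so $e_ty\in R_\rho$. Since $\tau(1-\sum_{t\le t_0}e_t)=(1-\tau(q))^{t_0}$, we get $\rho\in O(y,\eps)$. As $\tau(q)$ is arbitrarily small, $O(y,\eps)$ is dense.
\end{proof}

\subsection{The Isomorphism}

\begin{theorem}[Theorem \ref{C}]\label{thm:main}
Let $\Gamma$ be a bounded extension of $V_d$. There are trace preserving $*$-isomorphisms $\Phi_n\colon L(V_d)\to L(\Gamma)$ such that $\|\Phi_n(y)-y\|_2\to0$ for all $y\in L(V_d)$.
\end{theorem}

\begin{proof}
We construct, for each part, a unitary $U\in\cM(x,x\beta)$ arbitrarily close to $s$ in $\|\cdot\|_2$, in such a way that $\cD$ and these unitaries generate $\cM$.

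Take $u$ and $v_j$ from Proposition \ref{prop:spread}. For $g\in\cK$ directed from $i$ to $j$, put $\hat g=v_jgv_i^*$. This respects composition. By \eqref{eq:rec} and Proposition \ref{prop:spread}(1),
\[
p_ju\,\hat g\,u^*p_i=\widehat{\sigma g}\otimes w_jg_1w_i^*.
\]
So \eqref{eq:khat} holds, and for $j\ge2$,
\begin{equation}\label{eq:lambda}
u\hat\lambda_ju^*=p_j\big(\hat\lambda_j\hat k_{(j)}\otimes Z_j\big).
\end{equation}

For $j\ge2$ choose a projection $P_j\in Q_j$ of small positive trace that is orthogonal to $Z_j^*P_jZ_j$. Let $\Lambda_j$ be the unitary on $x^r\alpha$ given, on the $j$-th cell and $\alpha$, by
\[
\Lambda_j=1\otimes(1-P_j)+\hat\lambda_j^*\otimes P_j.
\]
Put $u'=\Lambda_2\cdots\Lambda_ru$. The $\Lambda_j$ commute with each other and with $B$, and they act trivially on the first cell. Hence \eqref{eq:khat} also holds for $u'$. Apply Proposition \ref{prop:baire} to $u'$, obtaining $R$ and a unitary $\rho\in R$ close to $1$ with $R_\rho=R$. Set $U=u'\rho$.

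Let $\cN$ be generated by $\cD$ and the unitaries $U$ of all the parts, and let $\delta$ be the distance to $\cN$. Since $B\subseteq\cD$, we have $R=R_\rho\subseteq\cN$. So $\cN$ contains every $\hat k$, as well as $\rho$ and $u'$.

Next we show that $\hat\lambda_j\in\cN$. Abbreviate $\lambda=\hat\lambda_j$, $k=\hat k_{(j)}$, $P=P_j$ and $P'=Z_j^*PZ_j$. For $j'\ne j$, the unitary $\Lambda_{j'}$ commutes with the right-hand side of \eqref{eq:lambda}. Conjugate \eqref{eq:lambda} by $\Lambda_j$, and write operators on the first cell, the $j$-th cell and $\alpha$, in this order. Using $PP'=0$, we get
\begin{align*}
u'\lambda u'^*&=p_jZ_j\big(1\otimes1\otimes(1-P')+\lambda^*\otimes1\otimes P'\big)(\lambda k\otimes1\otimes1)\\
&\qquad\cdot\big(1\otimes1\otimes(1-P)+1\otimes\lambda\otimes P\big)\\
&=p_jZ_j\big(\lambda k\otimes1\otimes(1-P-P')+k\otimes1\otimes P'+\lambda k\otimes\lambda\otimes P\big).
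\end{align*}
The three terms contain one, zero and two copies of $\lambda$. The elements $u',p_j,Z_j,k,P,P'$ all lie in $\cN$. Approximate the three terms separately; the errors are supported on orthogonal projections. With $\theta=\tau(P)=\tau(P')$, Lemma \ref{lem:delta}(4) gives
\[
\delta(\lambda)^2\le(1-2\theta)\delta(\lambda)^2+\theta\big(2\delta(\lambda)^2-\delta(\lambda)^4\big)=\delta(\lambda)^2-\theta\,\delta(\lambda)^4.
\]
Since $\theta>0$, we conclude that $\lambda\in\cN$.

Therefore $\cN$ contains every $\Lambda_j$, and so contains $u$, for every part. By Proposition \ref{prop:spread}(2) it contains $\cV$, and hence the $v_j$. It then contains $K$ and the $\lambda_j$, and so all of $\cG$. Thus $\cN=\cM$.

Now apply Proposition \ref{prop:free}, keeping the carets in $\cD$ and replacing each $s$ by $U$. This gives an isomorphism $\Phi\colon L(V_d)\to L(\Gamma)$. For $g\in V_d$, the unitary $\Phi(g)$ is a fixed word in the new generators, so it tends to $g$ as each $U$ tends to $s$. All the maps $\Phi$ are $\|\cdot\|_2$-isometries, so the convergence extends to $L(V_d)$.
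\end{proof}

\section{Applications to R\"over--Nekrashevych Groups}

\subsection{Spinal Groups and Bounded Automata}

\begin{corollary}[Theorem \ref{A}(1)]\label{cor:spinal}
If $G$ is a countable self-similar spinal group on $d$ letters, then $L(V_d(G))\cong L(V_d)$. In particular, the factor of R\"over's group is $L(V)$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:copies}, $V_d(G)$ is generated by $V_d$ and the directed generators of $G$. It is a bounded extension by Example \ref{ex:spinal}, so Theorem \ref{thm:main} applies.
\end{proof}

\begin{corollary}[Theorem \ref{A}(2)]\label{cor:bounded}
Let $G$ be a finitely generated self-similar group of bounded automata on $d$ letters. There is $n_0$ such that $L(V_{d^n}(G))\cong L(V_{d^n})$ whenever $n_0$ divides $n$.
\end{corollary}

\begin{proof}
Let $\Sigma$ be a finite generating set of $G$ that is closed under sections. Call $g\in\Sigma$ \emph{cyclic} if it is not finitary and $g|_\mu=g$ for some non-empty word $\mu=\mu_g$. All sections of such a $g$ at vertices off the ray $\mu^\infty$ are finitary. Otherwise each repetition of $\mu$ would contribute a further non-trivial section on all deep levels, contrary to boundedness. It follows that every section of an element of $\Sigma$ at depth at least $|\Sigma|$ is finitary or cyclic.

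Let $n_0$ be a common multiple of the lengths $|\mu_g|$ with $d^{n_0}>2|\Sigma|$, and let $n_0$ divide $n$. Over the alphabet $\A^n$, a cyclic $g$ is directed from the letter $\mu_g^{n/|\mu_g|}$ to its image under $g$. Its sides are all equal, and they are given by a finitary isomorphism of forests. By the first paragraph and Lemma \ref{lem:copies}, $V_{d^n}(G)$ is generated by $V_{d^n}$ and the cyclic elements.

The sides have bounded depth, so they generate a finite groupoid. They involve at most $2|\Sigma|<d^n$ letters, so this groupoid, extended by identities at the other letters, is not connected. Hence $V_{d^n}(G)$ is a bounded extension of $V_{d^n}$.
\end{proof}

\begin{remark}
We do not know whether one can always take $n=1$ in Corollary \ref{cor:bounded}. For example, Theorem \ref{thm:main} covers the adding machine in every base $d\ge3$, but not in base $2$. Some hypothesis on $G$ is certainly needed. The group $\mathbb Z^3\rtimes\mathrm{GL}_3(\mathbb Z)$ is self-similar on eight letters \cite{BS} and lacks the Haagerup property, so its R\"over--Nekrashevych group does not have the factor $L(V_8)$.
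\end{remark}

\subsection{Simple Groups}

Let $\A=\{0,1\}$ and let $F\le V$ be a finite group supported on $[0]$. A countable subgroup $K\le F^{\mathbb N}$, viewed as directed from $1$ to $1$, gives a bounded extension $\Gamma_K=\langle V,K\rangle$. By Theorem \ref{thm:main}, $L(\Gamma_K)\cong L(V)$. The next lemma is the usual double commutator argument; compare \cite{Ne04,BHM}.

\begin{lemma}\label{lem:simple}
Every proper quotient of $\Gamma_K$ is abelian, kills $V$, and identifies $k$ with $\sigma k$ for each $k\in K$.
\end{lemma}

\begin{proof}
A non-trivial normal subgroup contains an element $g$ that moves some cylinder off itself. If $a,b\in V$ are supported on that cylinder, then $[[a,g],b]=[a,b]$. So the normal subgroup meets $V$ non-trivially, and it contains $V$ by simplicity.

Write $\equiv$ for equality in the quotient. For directed $k\in\Gamma_K$, the elements $k^\mu$ with $\mu$ non-empty are conjugate under $V$, so they have the same image. By \eqref{eq:copies}, $k\equiv(\sigma k)^1$ and $k^1\equiv(\sigma k)^{11}$. Hence $k\equiv k^1$. Applying this to $\sigma k$ gives $\sigma k\equiv(\sigma k)^1\equiv k$. Finally, $k\equiv k^0$ and $k'\equiv k'^1$ commute for all $k,k'\in K$.
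\end{proof}

\begin{corollary}[Theorem \ref{B}]\label{cor:fp}
There are infinitely many pairwise non-isomorphic simple groups of type $\mathrm F_\infty$ whose von Neumann algebra is $L(V)$.
\end{corollary}

\begin{proof}
Let $F=\mathbb Z/2\mathbb Z$ exchange $[00]$ and $[01]$. For $m\ge2$, let $K_m$ be the group of the $2^m$ sequences satisfying $k_{t+m}=k_{t+1}+k_t$. Then $\Gamma_{K_m}$ is the R\"over--Nekrashevych group of a \v Suni\'c group, and it has type $\mathrm F_\infty$ by \cite{SZ}. The case $m=2$ is R\"over's group. In a proper quotient, $k\equiv\sigma^mk=(\sigma k)k\equiv k^2=1$ by Lemma \ref{lem:simple}. So $\Gamma_{K_m}$ is simple.

The germs of $\Gamma_{K_m}$ that fix $1^\infty$ have the form $1^a\eta\mapsto1^bk(\eta)$ with $k\in K_m$. Such a germ has finite order exactly when $a=b$. The elements of $K_m$ are periodic sequences, so there are exactly $2^m$ germs of finite order. At a point outside the orbit of $1^\infty$, all germs are canonical and the group of germs fixing the point is torsion-free. By Rubin's theorem \cite{Ru}, an isomorphism between two groups of homeomorphisms of $\Can$ that contain $V$ is induced by a homeomorphism. It therefore preserves the groups of germs, and so $m$ is an isomorphism invariant.
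\end{proof}

\begin{corollary}[Theorem \ref{B}]\label{cor:continuum}
There are continuum many pairwise non-isomorphic finitely generated simple groups whose von Neumann algebra is $L(V)$.
\end{corollary}

\begin{proof}
Let $F=A_5$ permute five disjoint cylinders in $[0]$. For $J\subseteq\mathbb N$ and $f\in F$, let $f_J$ have side $f$ at each $t\in J$ and trivial sides elsewhere. Put $K_J=\{f_J:f\in F\}$. The group $\Gamma_{K_J}$ is finitely generated, and it is simple by Lemma \ref{lem:simple} because $K_J$ is perfect.

Mark $\Gamma_{K_J}$ by a fixed finite generating set of $V$ and the elements $f_J$. For $f\ne1$, the element $f_J$ commutes with all elements of $V$ supported on $[1^{t-1}0]$ if and only if $t\notin J$. So the marked group determines $J$. A countable group has only countably many finite markings, so continuum many isomorphism classes occur.
\end{proof}

\end{document}
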